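\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Maximal operators along arbitrary directions]{On maximal operators
associated with arbitrary sets of directions in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Directional maximal operators; rectangles; reverse doubling
condition; Carleson embedding; directional singular integrals}

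\begin{abstract}
Let $M_V$ be the maximal operator over line segments of all lengths that point
in $N$ arbitrary directions of $\Rn$, $n\ge3$. We prove that its $L^2$ norm is
at most $C_nN^{\frac{n-2}{2(n-1)}}$, which is optimal. The earlier bounds for
arbitrary directions concerned segments of a single length and lost an
unbounded factor. The proof sums over all cells of a grid of simplices that
satisfies a reverse doubling condition adapted to the function. We then obtain
the same sharp bound for rectangles with $N$ arbitrary orientations and for
maximal directional singular integrals, and a bound for averages over
subspaces that is sharp up to logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Quantitative estimates for maximal averages along prescribed directions go back
to the work of C\'ordoba \cite{Cor}, Str\"omberg \cite{Str}, and Nagel, Stein
and Wainger \cite{NSW} in the late 1970s. If every direction is allowed,
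Nikodym's set shows that the maximal operator is unbounded on $L^p$ for each
finite $p$. The basic question is therefore how fast the norm can grow with the
number of directions. An extensive bibliography is collected in \cite{DP3}.

\begin{definition}
For $v\in\Rn\setminus\{0\}$ let
$$
M_vf(x)=\sup_{t>0}\frac1{2t}\int_{-t}^t|f(x-sv)|\,ds,\qquad
H_vf(x)=\frac1\pi\,\mathrm{p.v.}\int_\R f(x-sv)\frac{ds}s .
$$
For a finite set $V\subset\Sn$ put $M_Vf=\max_{v\in V}M_vf$ and
$H_Vf=\max_{v\in V}|H_vf|$. The single-scale version of $M_V$ is
$$
A_Vf(x)=\max_{v\in V}\frac12\int_{-1}^1|f(x-sv)|\,ds .
$$
\end{definition}

In the plane, Str\"omberg treated equally spaced directions. Some twenty years
later Katz showed that no other set is worse.

\medskip
\noindent\textbf{Theorem A} (\cite{Katz}).
If $V\subset S^1$ and $\#V\le N$, then
$\|M_Vf\|_{L^2(\R^2)}\le C\log(2N)\|f\|_{L^2(\R^2)}$.
\medskip

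For $n\ge3$, evenly spread directions and the indicator function of a ball show
that the $L^2$ norm can be as large as $N^{\frac{n-2}{2(n-1)}}$. The higher
dimensional counterpart of Katz's theorem would be the inequality
\begin{equation}\label{problem}
\|M_Vf\|_{L^2(\Rn)}\le C_nN^{\frac{n-2}{2(n-1)}}\|f\|_{L^2(\Rn)}
\qquad\text{for every $V$ with }\#V\le N .
\end{equation}
Kim \cite{Kim} proved \eqref{problem} for equidistributed sets $V$. For
arbitrary sets, two related operators have been estimated. Demeter \cite{Dem}
obtained the bound $N^{1/4}\log N$ for $A_V$ in $\R^3$, and polynomial
partitioning later gave the following results.

\medskip
\noindent\textbf{Theorem B} (Di Plinio and Parissis \cite{DP1}).
If $n\ge3$, $\#V\le N$ and $\varepsilon>0$, then
$$
\|A_Vf\|_{L^2(\Rn)}\le C_{n,\varepsilon}N^{\frac{n-2}{2(n-1)}+\varepsilon}\|f\|_{L^2(\Rn)} .
$$

\noindent\textbf{Theorem C} (Kim and Pramanik \cite{KP}).
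If $n\ge3$, $\#V\le N$ and $\varepsilon>0$, then
$$
\|H_Vf\|_{L^2(\Rn)}\le C_{n,\varepsilon}N^{\frac{n-2}{2(n-1)}+\varepsilon}\|f\|_{L^2(\Rn)} .
$$

Both papers reduce the loss $N^\varepsilon$ considerably when $n=3$. Theorem B
relies on the fact that a single-scale average hardly sees frequencies far from
the hyperplane $v^\perp$. Theorem C relies on the fact that the multiplier of
$H_v$ is constant on each side of $v^\perp$. Neither property survives a
supremum over all lengths. To our knowledge \eqref{problem} has remained open
for every $n\ge3$, even with an extra factor $N^\varepsilon$. The recent
advances on the Kakeya problem \cite{WZ}, \cite{OAI} concern tubes of a given
width $\delta$ and lose powers of $\delta$, so they do not directly give bounds
in terms of $N$ alone.

In this paper we prove \eqref{problem}, with no loss. Our argument resembles in part the
treatment of the fractional strong maximal operator by Cao, Xue and Yabuta
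\cite{CXY}, which builds on Tachizawa \cite{Tac}. They use no covering lemma.
Instead they replace the supremum over dyadic rectangles by the sum over
\emph{all} of them, and control this sum by a Carleson embedding in which a
reverse doubling condition supplies geometric decay.

We work in the space of directions, where reverse doubling can be
arranged rather than assumed. Given $f$, we construct a nested grid of
simplices of directions. To each simplex we attach a set of frequencies that
contains every $\xi$ for which $\xi^\perp$ cuts the simplex, and whose
$|\widehat f|^2$-mass drops by a fixed factor from parent to child. On the
remaining frequencies, the Poisson averages along all directions of the simplex
and at all scales are dominated by a single strong maximal function. The sum
over the grid is then a geometric series. We stop it when the number of cells
reaches $N$, and its last term is the right side of \eqref{problem}.

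Several other ingredients are borrowed. Fitting a filtration to the function
being estimated is the idea of Christ and Kiselev \cite{CK}. The grid is a
continuous form of Chazelle's hierarchical cuttings \cite{Cha}, and our proof
of its existence follows his argument and the random sampling of Clarkson
\cite{Cla}. Controlling the frequencies away from the hyperplanes $v^\perp$ by
a strong maximal function goes back to \cite{NSW}; see also \cite{ASV},
\cite{KL}, \cite{PR}. Counting the hyperplanes that cut a cell of directions is
central to \cite{DP1} and \cite{KP}.

Section 2 contains the statements. In Section 3 we build the grid, establish
the embedding and deduce \eqref{problem}. Section 4 iterates the embedding to
treat rectangles and subspaces. Section 5 deals with singular integrals and
with an off-diagonal estimate in which all directions are allowed.

\section{Definitions and main results}

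We write $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ and
$\|\cdot\|_p=\|\cdot\|_{L^p(\Rn)}$. Constants $C$ and $c$ depend only on the
dimensions and exponents involved.

\begin{definition}[\textbf{Rectangles and subspaces}]
If $\mathcal O$ is a finite set of orthonormal bases of $\Rn$, let
$$
M_{\mathcal O}f(x)=\sup_{R\ni x}\frac1{|R|}\int_R|f(y)|\,dy,
$$
where $R$ runs over the rectangles whose edges are parallel to the vectors of
some basis in $\mathcal O$. If $\Sigma$ is a finite set of $k$-dimensional
subspaces of $\Rn$, let
$$
M_\Sigma f(x)=\max_{\sigma\in\Sigma}\,\sup_{t>0}\frac1{t^k}
\int_{\{y\in\sigma:\,|y|\le t\}}|f(x-y)|\,d\mathcal H^k(y).
$$
\end{definition}

\begin{definition}[\textbf{Directional singular integrals}]\label{def sing}
Suppose that for each $v\in V$ we are given $m_v\in C^n(\R\setminus\{0\})$ with
$|s^jm_v^{(j)}(s)|\le1$ for $0\le j\le n$. Define
$\widehat{T_vf}(\xi)=m_v(v\cdot\xi)\widehat f(\xi)$ and
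$$
T_Vf=\max_{v\in V}|T_vf|,\qquad
H_V^*f(x)=\max_{v\in V}\,\sup_{t>0}\Big|\frac1\pi\int_{|s|>t}f(x-sv)\frac{ds}s\Big|.
$$
\end{definition}

\begin{definition}[\textbf{Poisson averages}]
For $v\neq0$ and $t>0$ let
$$
P_t^vf(x)=\frac1\pi\int_\R f(x-sv)\frac{t\,ds}{t^2+s^2},
\qquad\text{so that}\qquad
\widehat{P^v_tf}(\xi)=e^{-2\pi t|v\cdot\xi|}\widehat f(\xi).
$$
We let $P_0^v$ be the identity and put $P_*^vf=\sup_{t\in\Q,\,t>0}|P_t^vf|$.
\end{definition}

Let $1\le d\le n-1$. By a \emph{$d$-simplex} we mean the convex hull of $d+1$
linearly independent vectors of $\Rn$. Its interior is taken in its affine
hull, and the \emph{cone over it} consists of the positive multiples of its
points. The set of frequencies that cut $K\subset\Rn$ is
$$
\Gamma(K)=\{\xi\in\Rn:\ \xi\cdot a>0>\xi\cdot b\ \text{ for some }a,b\in K\}.
$$
This set increases with $K$ and is unchanged if $K$ is replaced by its convex
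hull.

\begin{definition}[\textbf{Reverse doubling grid}]
Let $\Delta_0$ be a $d$-simplex, $\nu$ a Borel probability measure on $\Rn$,
and $\rho>1$. A \emph{reverse doubling grid} for $(\Delta_0,\nu)$ with ratio
$\rho$ consists of finite families $\D_0,\D_1,\dots$ of $d$-simplices and of
Borel sets $G(\Delta)\supset\Gamma(\Delta)$, one for each simplex, such that:
\begin{enumerate}
\item[(i)] $\D_0=\{\Delta_0\}$ and $G(\Delta_0)=\Rn$;
\item[(ii)] $\D_{l+1}$ is obtained by dividing each member of $\D_l$ into
simplices with disjoint interiors, called its children;
\item[(iii)] if $\Delta$ is a child of $\Delta^*$, then
$G(\Delta)\subset G(\Delta^*)$ and $\rho\,\nu(G(\Delta))=\nu(G(\Delta^*))$.
\end{enumerate}
\end{definition}

\begin{remark}
Condition (iii) takes the place of the dyadic reverse doubling condition of
\cite{CXY}. It gives $\nu(G(\Delta))=\rho^{-l}$ for $\Delta\in\D_l$. Unlike
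dyadic rectangles of one shape, the sets $G(\Delta)$ of one generation overlap,
so the number of cells has to be controlled as well.
\end{remark}

Our main result is the first of the following theorems.

\begin{theorem}[\textbf{Sharp estimates for $M_V$}]\label{thm main}
Let $n\ge3$ and $1<p\le2$. For every $V\subset\Sn$ with $\#V\le N$,
\begin{equation}\label{main}
\|M_Vf\|_p\le CN^{\frac{n-p}{p(n-1)}}\|f\|_p .
\end{equation}
For every $N$ there is such a set $V$ for which the norm of $M_V$ on $L^p$ is
at least $cN^{\frac{n-p}{p(n-1)}}$.
\end{theorem}

\begin{theorem}[\textbf{Sharp estimate for $M_{\mathcal O}$}]\label{thm rect}
Let $n\ge3$ and $\#\mathcal O\le N$. Then
$$
\|M_{\mathcal O}f\|_2\le CN^{\frac{n-2}{2(n-1)}}\|f\|_2,
$$
and the order of growth in $N$ is optimal.
\end{theorem}

\begin{theorem}[\textbf{Estimate for $M_\Sigma$}]\label{thm sub}
Let $1\le k\le n-2$, and let $\Sigma$ consist of at most $N$ subspaces of
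dimension $k$. Then
$$
\|M_\Sigma f\|_2\le CN^{\frac{n-k-1}{2(n-k)}}(\log 2N)^{k-1}\|f\|_2,
$$
and the power of $N$ is optimal.
\end{theorem}

\begin{theorem}[\textbf{Sharp estimates for singular integrals}]\label{thm sing}
Let $n\ge3$, $1<p\le2$ and $\#V\le N$. Then
$$
\|T_Vf\|_p+\|H_V^*f\|_p\le CN^{\frac{n-p}{p(n-1)}}\|f\|_p .
$$
The order of growth in $N$ is optimal already for $H_V$.
\end{theorem}

\begin{theorem}[\textbf{Off-diagonal estimate for all directions}]\label{thm all}
Let $n\ge2$ and $1<q<\infty$. The inequality
$$
\Big\|\sup_{v\in\Sn}\sup_{t>0}|P_t^vf|\Big\|_q\le C\|\widehat f\|_{q'}
$$
holds for all Schwartz functions $f$ if and only if $q>n$.
\end{theorem}

\begin{remark}
Theorems \ref{thm main} and \ref{thm sing} remove the $\varepsilon$ from
Theorems B and C, and allow all scales and all truncations. The single-scale
case of Theorem \ref{thm sub}, with $N^\varepsilon$ in place of the logarithm,
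is proved in \cite{DP2}, where the case $k=n-1$ is also treated.

We do not know whether the logarithm in Theorem \ref{thm sub} is needed when
$k\ge2$. We make no claim of sharp bounds for $2<p\le n$, a range that contains
the Nikodym maximal problem. Nor do we consider the refinements in \cite{DP1},
\cite{KP} for directions lying on an algebraic variety.
\end{remark}

\section{Proof of Theorem \ref{thm main}}

The proof rests on three lemmas. The first provides the grid. It is Chazelle's
construction \cite{Cha} with a measure in place of a finite set of hyperplanes,
and we give the argument in full.

\begin{lemma}[Existence of reverse doubling grids]\label{lem grid}
For each $d\ge1$ there are constants $\rho\ge2$ and $C_0\ge1$, depending only
on $d$, with the following property. For every $d$-simplex $\Delta_0$ and every
absolutely continuous probability measure $\nu$ on $\Rn$, there is a reverse
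doubling grid for $(\Delta_0,\nu)$ with ratio $\rho$ such that
\begin{equation}\label{count}
\#\D_l\le C_0\,\rho^{ld}\qquad\text{for all }l\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $m=\lceil\rho\log^2\rho\rceil$, $m'=m+d+1$ and
$\varepsilon=(d+1)^{-4}\rho^{-1}$. We fix $\rho\ge3$ so large that $m>2d$ and
\begin{equation}\label{choice}
(m')^{2d}(1-\varepsilon)^{m-2d}<\frac12,\qquad
2^dd!\,(d+1)(m')^{d-1}\le\frac{\rho^d}2 .
\end{equation}
This is possible because $\varepsilon m\ge(d+1)^{-4}\log^2\rho$, while
$\log m'=O(\log\rho)$ and $(m')^{d-1}=o(\rho^d)$.

Let $E$ be the affine hull of $\Delta_0$, and write $h_\xi=E\cap\xi^\perp$. The
vertices of $\Delta_0$ are linearly independent. Hence the linear map that
sends $\xi$ to the function $u\mapsto\xi\cdot u$ on $E$ is onto the space of
affine functions on $E$, and it preserves absolute continuity of measures. For
a $d$-simplex $\Delta\subset E$, let $w(\Delta)$ be the
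$\nu^{\otimes d}$-measure of the set of $(\xi_1,\dots,\xi_d)$ for which
$h_{\xi_1}\cap\dots\cap h_{\xi_d}$ is a single point of the interior of
$\Delta$.

Suppose that $\D_l$ and its sets $G(\Delta)$ have been constructed. The members
of $\D_l$ have disjoint interiors, so
\begin{equation}\label{sum w}
\sum_{\Delta\in\D_l}w(\Delta)\le1 .
\end{equation}
Fix $\Delta\in\D_l$ and let $\nu_\Delta=\rho^l\,\nu|_{G(\Delta)}$, which is a
probability measure.

\smallskip
\noindent\textbf{$\bullet$ Choice of hyperplanes.}
Draw $\xi_1,\dots,\xi_m$ independently with law $\nu_\Delta$. Consider the $m'$
hyperplanes of $E$ consisting of $h_{\xi_1},\dots,h_{\xi_m}$ and the $d+1$
hyperplanes spanned by the facets of $\Delta$. Almost surely any $d$ of them
meet in exactly one point, which we call a \emph{node}, and no $d+1$ of them
have a common point. Indeed, these properties can fail only on the zero sets of
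finitely many determinants, none of which vanishes identically.

At most $(d+1)(m')^{d-1}$ nodes lie on a facet hyperplane. The expected number
of nodes in the interior of $\Delta$ is at most $m^d\rho^{ld}w(\Delta)$. By
Markov's inequality, with probability at least $3/4$ the number $X$ of nodes in
$\Delta$ satisfies
\begin{equation}\label{nodes}
X\le4m^d\rho^{ld}w(\Delta)+(d+1)(m')^{d-1}.
\end{equation}

Call a pair of nodes $a,b$ \emph{bad} if
$\nu_\Delta(\Gamma(\{a,b\}))>\varepsilon$ and no $\xi_i$ belongs to
$\Gamma(\{a,b\})$. Fix the two sets of $d$ indices that define $a$ and $b$, and
condition on the at most $2d$ random hyperplanes involved. The other $\xi_i$
are independent of these, so the pair is bad with probability at most
$(1-\varepsilon)^{m-2d}$. There are at most $(m')^{2d}$ choices of the two
index sets. By \eqref{choice}, with probability more than $1/2$ there is no bad
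pair.

We may therefore fix $\xi_1,\dots,\xi_m$ so that the hyperplanes are in general
position, \eqref{nodes} holds, and no pair is bad.

\smallskip
\noindent\textbf{$\bullet$ The children of $\Delta$.}
The hyperplanes $h_{\xi_i}$ cut $\Delta$ into closed convex polytopes whose
vertices are nodes. The children of $\Delta$ are defined to be the
$d$-simplices of the barycentric subdivisions of these polytopes.

By general position, each vertex of such a polytope lies on exactly $d$ of its
facets. So each vertex belongs to $d!$ complete flags of faces, that is, to
$d!$ simplices of the subdivision of that polytope. A node is a vertex of at
most $2^d$ polytopes. Thus $\Delta$ has at most $2^dd!\,X$ children.

Let $\Delta'$ be a child, contained in the polytope $\Pi$. By Carath\'eodory's
theorem, $\Delta'$ lies in the convex hull of a set $F$ of at most $(d+1)^2$
vertices of $\Pi$. Therefore
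$$
\Gamma(\Delta')\subset\bigcup_{a,b\in F}\Gamma(\{a,b\}).
$$
No $\xi_i$ belongs to $\Gamma(\Pi)$ and no pair is bad, so each set in this
union has $\nu_\Delta$-measure at most $\varepsilon$. Since
$\Gamma(\Delta')\subset\Gamma(\Delta)\subset G(\Delta)$, we obtain
$$
\nu(\Gamma(\Delta'))=\rho^{-l}\nu_\Delta(\Gamma(\Delta'))
\le\rho^{-l}(d+1)^4\varepsilon=\rho^{-l-1}.
$$
As $\nu$ has no atoms, there is a Borel set $G(\Delta')$ with
$\Gamma(\Delta')\subset G(\Delta')\subset G(\Delta)$ and
$\nu(G(\Delta'))=\rho^{-l-1}$. This completes the construction of $\D_{l+1}$.

\smallskip
\noindent\textbf{$\bullet$ The number of cells.}
Summing \eqref{nodes} over $\Delta\in\D_l$ and using \eqref{sum w} and
\eqref{choice}, we get
$$
\#\D_{l+1}\le2^{d+2}d!\,m^d\rho^{ld}+\frac{\rho^d}2\,\#\D_l .
$$
Induction on $l$ now gives \eqref{count} with $C_0=2^{d+3}d!\,(m/\rho)^d$.
\end{proof}

We next record some standard facts. By the one-dimensional maximal theorem and
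Fubini's theorem, $M_v$ is of weak type $(1,1)$ and is bounded on $L^q$ for
$q>1$, with constants independent of $v\ne0$. Moreover, for $t\ge0$ and
$f\in L^2$, almost everywhere
\begin{equation}\label{poisson}
|P_t^vf|\le M_vf,\qquad|f|\le P_*^vf,\qquad M_vf\le\pi P_*^v|f| .
\end{equation}
The last inequality holds because the Poisson kernel is at least $1/(2\pi t)$
on $[-t,t]$.

For a $d$-simplex $\Delta$ with vertices $b_0,\dots,b_d$, put
$$
\mathcal M_\Delta=M_{b_0}\circ M_{b_1}\circ\dots\circ M_{b_d}.
$$
This is an iterated form of the strong maximal operator in the coordinates
given by the vertices. However flat the simplex may be,
\begin{equation}\label{strong}
\|\mathcal M_\Delta g\|_q\le C_{d,q}\|g\|_q,\qquad1<q<\infty .
\end{equation}
The second lemma is the step that handles all scales at once.

\begin{lemma}[Factorization on a simplex]\label{lem factor}
Let $\Delta$ be a $d$-simplex, and let $g\in L^2$ satisfy $\widehat g=0$ almost
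everywhere on $\Gamma(\Delta)$. Then for every $v$ in the cone over $\Delta$,
$$
P_*^vg\le\mathcal M_\Delta g\qquad\text{almost everywhere.}
$$
\end{lemma}

\begin{proof}
Write $v=\sum_i\lambda_ib_i$ with $\lambda_i\ge0$. If
$\xi\notin\Gamma(\Delta)$, the numbers $b_i\cdot\xi$ are all nonnegative or all
nonpositive. Hence $|v\cdot\xi|=\sum_i\lambda_i|b_i\cdot\xi|$, and
$$
e^{-2\pi t|v\cdot\xi|}=\prod_{i=0}^de^{-2\pi\lambda_it|b_i\cdot\xi|}.
$$
It follows that $P^v_tg=P^{b_0}_{\lambda_0t}\cdots P^{b_d}_{\lambda_dt}g$. Now
apply the first inequality of \eqref{poisson} $d+1$ times and take the supremum
over rational $t$.
\end{proof}

A grid decomposes any $f\in L^2$ as follows. For a cell $\Delta$, with parent
$\Delta^*$ if $\Delta\ne\Delta_0$, define $f_\Delta$ and $f^\Delta$ by
$$
\widehat{f_\Delta}=\widehat f\,\one_{G(\Delta^*)\setminus G(\Delta)},\qquad
\widehat{f^\Delta}=\widehat f\,\one_{G(\Delta)} .
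$$
Then $\widehat{f_\Delta}$ vanishes on $\Gamma(\Delta)$. If $v$ lies in the cone
over $\Delta_0$, we can choose cells $\Delta_l(v)\in\D_l$, each a child of the
previous one, whose cones all contain $v$. For every $L\ge0$ we then have
\begin{equation}\label{telescope}
f=\sum_{l=1}^Lf_{\Delta_l(v)}+f^{\Delta_L(v)} .
\end{equation}

The third lemma plays the role that the Carleson embedding theorem for dyadic
rectangles has in \cite{CXY}. Put
$$
\gamma_d=\frac{d-1}{2d},\qquad
\Lambda_{d,\beta}(N)=
\begin{cases}
N^{\gamma_d},&0\le\beta<\gamma_d,\\
N^{\gamma_d}\log(2N),&\beta=\gamma_d .
\end{cases}
$$

\begin{lemma}[Embedding over the grid]\label{lem embed}
Let $W\subset\Rn$ be a subspace of dimension $d+1\ge2$, and let
$v_1,\dots,v_N\in W\setminus\{0\}$. Let $S_1,\dots,S_N$ be sublinear operators
from $L^2$ to nonnegative functions. Assume that for some $B>0$ and
$0\le\beta\le\gamma_d$:
\begin{enumerate}
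\item[(a)] $\|S_jg\|_2\le B\|g\|_2$ for all $j$ and all $g\in L^2$;
\item[(b)] if the cone over a $d$-simplex $\Delta\subset W$ contains $v_j$ for
every $j$ in a nonempty set $J$, and $\widehat g=0$ almost everywhere on
$\Gamma(\Delta)$, then
$$
\big\|\max_{j\in J}S_jg\big\|_2\le B\,(\#J)^\beta\|g\|_2 .
$$
\end{enumerate}
Then, for all $f\in L^2$,
$$
\big\|\max_{1\le j\le N}S_jf\big\|_2\le C_{d,\beta}\,B\,\Lambda_{d,\beta}(N)\|f\|_2 .
$$
\end{lemma}

\begin{proof}
Take a basis $a_0,\dots,a_d$ of $W$. The cones over the $2^{d+1}$ simplices
with vertices $\pm a_0,\dots,\pm a_d$ cover $W\setminus\{0\}$. It is thus
enough to estimate the maximum over those $j$ for which $v_j$ lies in the cone
over one of these simplices, say $\Delta_0$. Below, $j$ is restricted in this
way.

Normalize $\|f\|_2=1$ and apply Lemma \ref{lem grid} with
$d\nu=|\widehat f|^2d\xi$. By Plancherel's theorem and reverse doubling,
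\begin{equation}\label{mass}
\|f_\Delta\|_2^2\le\rho^{1-l},\qquad\|f^\Delta\|_2^2=\rho^{-l},\qquad\Delta\in\D_l .
\end{equation}
Let $L\ge0$ be the integer with $\rho^{Ld}\le N<\rho^{(L+1)d}$. For
$\Delta\in\D_l$ put $J(\Delta)=\{j:\Delta_l(v_j)=\Delta\}$, and omit from the
sums below the cells for which this set is empty.

We apply $S_j$ to \eqref{telescope} and replace the one cell of each generation
that occurs there by the sum over all cells of that generation. This gives,
almost everywhere,
\begin{equation}\label{pointwise}
\max_jS_jf\le\sum_{l=1}^L\Big(\sum_{\Delta\in\D_l}\max_{j\in J(\Delta)}(S_jf_\Delta)^2\Big)^{1/2}
+\Big(\sum_j\big(S_jf^{\Delta_L(v_j)}\big)^2\Big)^{1/2}.
\end{equation}

For fixed $l$ the sets $J(\Delta)$ are disjoint. By (b), \eqref{mass},
H\"older's inequality and \eqref{count}, the square of the $L^2$ norm of the
$l$-th term is at most
\begin{align*}
B^2\rho^{1-l}\sum_{\Delta\in\D_l}(\#J(\Delta))^{2\beta}
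&\le B^2\rho^{1-l}N^{2\beta}(C_0\rho^{ld})^{1-2\beta}\\
&\le CB^2N^{2\beta}\rho^{2ld(\gamma_d-\beta)} .
\end{align*}
Since $\rho^{Ld}\le N$, the first sum in \eqref{pointwise} has norm at most
$$
CBN^\beta\sum_{l=1}^L\rho^{ld(\gamma_d-\beta)}\le CB\Lambda_{d,\beta}(N).
$$
By (a) and \eqref{mass}, the last term in \eqref{pointwise} has norm at most
$$
B(N\rho^{-L})^{1/2}\le B\big(\rho N^{1-1/d}\big)^{1/2}=\rho^{1/2}BN^{\gamma_d}.
$$
Adding the two estimates proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm main}}]
(I). \emph{The case $p=2$.} Enumerate $V$ as $v_1,\dots,v_N$, with repetitions
if necessary. We apply Lemma \ref{lem embed} with $W=\Rn$, $d=n-1$,
$S_j=P_*^{v_j}$ and $\beta=0$. Condition (a) follows from \eqref{poisson}.
Condition (b) follows from Lemma \ref{lem factor} and \eqref{strong}. Since
$n\ge3$, we have $\beta<\gamma_{n-1}$. By the last inequality of
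\eqref{poisson},
$$
\|M_Vf\|_2\le\pi\big\|\max_jP_*^{v_j}|f|\big\|_2\le CN^{\frac{n-2}{2(n-1)}}\|f\|_2 .
$$

(II). \emph{The case $1<p<2$.} Summing over $v\in V$ shows that $M_V$ is of
weak type $(1,1)$ with constant $CN$. The exponent $\frac{n-p}{p(n-1)}$ is an
affine function of $1/p$. It equals $1$ at $p=1$ and $\gamma_{n-1}$ at $p=2$.
So the Marcinkiewicz interpolation theorem gives \eqref{main}.

(III). \emph{Sharpness.} We recall the usual example. The norm of $M_V$ is at
least $1$, so we may assume that $N$ is large. Let $V$ be a maximal
$\delta$-separated subset of $\Sn$, where $\delta=C_nN^{-1/(n-1)}<1/8$ and
$C_n$ is chosen so that $\#V\le N$. Let $f=\one_{B(0,2)}$.

If $\frac1{2\delta}\le|x|\le\frac1\delta$, there is $v\in V$ with
$|x-|x|v|\le1$. Then $f(x-sv)=1$ for $|s-|x||<1$, and hence
$M_Vf(x)\ge\delta/2$. Integrating over this annulus, we find
$$
\|M_Vf\|_p\ge c\,\delta^{1-n/p}\ge cN^{\frac{n-p}{p(n-1)}} .\qedhere
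$$
\end{proof}

\begin{remark}
For $n=2$ we have $\beta=\gamma_1=0$, and part (I) becomes a proof of
Theorem A.
\end{remark}

\section{Proofs of Theorems \ref{thm rect} and \ref{thm sub}}

Both theorems come from applying Lemma \ref{lem embed} to one direction at a
time. For nonzero subspaces $W_1,\dots,W_k$ of $\Rn$, let
$A(W_1,\dots,W_k;N)$ be the least constant $A$ such that
$$
\Big\|\max_{1\le j\le N}\ \sup_{t_1,\dots,t_k}
\big|P_{t_1}^{v_{j,1}}\cdots P_{t_k}^{v_{j,k}}f\big|\Big\|_2\le A\|f\|_2
$$
for all $f\in L^2$ and all choices of $v_{j,i}\in W_i\setminus\{0\}$. The
supremum is over positive rational $t_1,\dots,t_k$. For an empty list of
subspaces the constant is $1$.

\begin{proposition}[\textbf{Adding one direction}]\label{prop iterate}
Let $\dim W_1=d+1\ge2$ and $0\le\beta\le\gamma_d$. Suppose that
$A(W_2,\dots,W_k;N')\le B(N')^\beta$ for $1\le N'\le N$. Then
$$
A(W_1,\dots,W_k;N)\le C_{d,\beta}\,B\,\Lambda_{d,\beta}(N).
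$$
\end{proposition}

\begin{proof}
Put
$$
S_jg=\sup_{t_1,\dots,t_k}\big|P_{t_1}^{v_{j,1}}\cdots P_{t_k}^{v_{j,k}}g\big|,\qquad
S_j'g=\sup_{t_2,\dots,t_k}\big|P_{t_2}^{v_{j,2}}\cdots P_{t_k}^{v_{j,k}}g\big| .
$$
We verify the hypotheses of Lemma \ref{lem embed} for $W=W_1$ and
$v_j=v_{j,1}$, with $CB$ in place of $B$. Condition (a) holds because
$S_jg\le M_{v_{j,1}}(S_j'g)$.

Let $\Delta$, $J$ and $g$ be as in (b). The Fourier transform of
$P_{t_2}^{v_{j,2}}\cdots P_{t_k}^{v_{j,k}}g$ also vanishes on $\Gamma(\Delta)$.
Applying Lemma \ref{lem factor} to this function, we get
$$
\max_{j\in J}S_jg\le\mathcal M_\Delta\big(\max_{j\in J}S_j'g\big).
$$
By \eqref{strong} and the hypothesis, the right side has norm at most
$CB(\#J)^\beta\|g\|_2$.
\end{proof}

To avoid logarithms in Theorem \ref{thm rect}, we place the edges of a
rectangle in subspaces of decreasing dimension. This is done by Gaussian
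elimination.

\begin{proposition}\label{prop gauss}
Let $u_1,\dots,u_n$ be an orthonormal basis of $\Rn$. There are a permutation
$\tau$ of $\{1,\dots,n\}$ and vectors $w_1,\dots,w_n$ such that:
\begin{enumerate}
\item[(i)] the coordinates of $w_i$ with indices $\tau(1),\dots,\tau(i-1)$
vanish;
\item[(ii)] $u_i=w_i+\sum_{j<i}c_{ij}w_j$, where $|c_{ij}|\le C_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $w_j$ and $\tau(j)$ have been chosen for $j<i$, with $|w_j|\ge1$
and $|w_j(\tau(j))|\ge|w_j|/\sqrt n$. Start with $z=u_i$. For $j=1,\dots,i-1$
in turn, replace $z$ by $z-c_{ij}w_j$, where
$c_{ij}=z(\tau(j))/w_j(\tau(j))$. This step makes the coordinate $\tau(j)$ zero
and, by (i), keeps the zeros created earlier. Also
$|c_{ij}|\le|c_{ij}w_j|\le\sqrt n\,|z|$, so each step multiplies $|z|$ by at
most $1+\sqrt n$. Hence the $c_{ij}$ are bounded in terms of $n$.

Let $w_i$ be the final vector. It differs from $u_i$ by a combination of
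$u_1,\dots,u_{i-1}$, so $|w_i|\ge1$. Let $\tau(i)$ be the index of a coordinate
of $w_i$ of largest modulus. By (i), this index has not been used before.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm rect}}]
Add to $\mathcal O$ all reorderings of its bases, which multiplies $N$ by at
most $n!$. It then suffices to consider rectangles $R\ni x$ with edges parallel
to $u_1,\dots,u_n$, where $(u_i)\in\mathcal O$, and with side lengths
$r_1\ge\dots\ge r_n$.

Take $\tau$ and $w_1,\dots,w_n$ from Proposition \ref{prop gauss}. They depend
on the ordered basis only. If $|s_i|\le r_i$ for all $i$, then
$$
\sum_is_iu_i=\sum_j\Big(s_j+\sum_{i>j}c_{ij}s_i\Big)w_j .
$$
Since the $r_i$ decrease, the coefficient of $w_j$ has modulus at most $Kr_j$,
with $K=K(n)$. Thus
$$
R\subset\Big\{x-\sum_js_jw_j:\ |s_j|\le Kr_j\Big\},
$$
and $|\det(w_1,\dots,w_n)|=1$ by (ii). Choosing rational
$t_j\in[Kr_j,2Kr_j]$, we obtain
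$$
\frac1{|R|}\int_R|f|\le C\,P_{t_1}^{w_1}\cdots P_{t_n}^{w_n}|f|(x).
$$

We group the bases according to $\tau$. Within one group, $w_i$ belongs to the
fixed subspace $W_i=\{y:y_{\tau(1)}=\dots=y_{\tau(i-1)}=0\}$, of dimension
$n-i+1$. So it remains to estimate $A(W_1,\dots,W_n;N)$.

Since $W_n$ is a line, $A(W_n;N)\le C$. Proposition \ref{prop iterate} with
$d=1$ and $\beta=0$ gives
$$
A(W_{n-1},W_n;N)\le C\log(2N)\le CN^{1/8}.
$$
As $1/8<\gamma_2<\gamma_3<\cdots$, the applications of the proposition with
$d=2,\dots,n-1$ produce no logarithm. They give
$A(W_{n-d},\dots,W_n;N)\le CN^{\gamma_d}$, and the case $d=n-1$ is the required
bound.

For sharpness, take $V$, $f$, $x$ and $v$ as in part (III) of the proof of
Theorem \ref{thm main}, and complete each element of $V$ to an orthonormal
basis. Consider the rectangle centered at $x$ with half-length $|x|+1$ along
$v$ and half-width $1$ in the other directions. It contains the ball
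$B(x-|x|v,1)$, on which $f=1$. Hence $M_{\mathcal O}f(x)\ge c\delta$, and we
conclude as before.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm sub}}]
Put $d=n-k\ge2$, and let $e_1,\dots,e_n$ be the standard basis. By the
Cauchy--Binet formula, each $\sigma\in\Sigma$ projects onto some coordinate
$k$-plane with Jacobian at least $\binom nk^{-1/2}$. After splitting $\Sigma$
into $\binom nk$ parts and relabeling the coordinates, we may assume that this
plane is spanned by $e_1,\dots,e_k$ for all $\sigma$.

Let $v_{\sigma,i}$ be the vector of $\sigma$ that projects to $e_i$. It belongs
to $W_i=\operatorname{span}(e_i,e_{k+1},\dots,e_n)$, which has dimension $d+1$.
Every $y\in\sigma$ equals $\sum_{i\le k}y_iv_{\sigma,i}$, and $|y_i|\le|y|$.
Therefore
$$
M_\Sigma f\le C\max_{\sigma\in\Sigma}\ \sup_{t\in\Q,\,t>0}
P_t^{v_{\sigma,1}}\cdots P_t^{v_{\sigma,k}}|f| .
$$
Proposition \ref{prop iterate} with $\beta=0$ gives
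$A(W_k;N)\le CN^{\gamma_d}$. Each of the $k-1$ further applications, now with
$\beta=\gamma_d$, costs a factor $C\log(2N)$. This proves the upper bound.

For the lower bound, write $\Rn=\R^{d+1}\times\R^{k-1}$. Take the set $V$ of
part (III) in $\R^{d+1}$, so that $\delta=CN^{-1/d}$, and let
$\Sigma=\{\R v\times\R^{k-1}:v\in V\}$. Let $f(x',x'')$ be the indicator
function of $\{|x'|<2,\ |x''|<2/\delta\}$. Taking $t=3/\delta$, we see that
$M_\Sigma f\ge c\delta$ when $\frac1{2\delta}\le|x'|\le\frac1\delta$ and
$|x''|\le\frac1\delta$. Hence
$\|M_\Sigma f\|_2\ge c\,\delta^{(1-d)/2}\|f\|_2\ge cN^{\gamma_d}\|f\|_2$.
\end{proof}

\section{Singular integrals and the set of all directions}

For general multipliers we use two published results. Let $1<r<\infty$. A
weight $w$ belongs to $A_{r,\mathcal R}$ if
$$
[w]_r=\sup_R\Big(\frac1{|R|}\int_Rw\Big)\Big(\frac1{|R|}\int_Rw^{1-r'}\Big)^{r-1}<\infty,
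$$
where $R$ runs over the rectangles with sides parallel to the axes.

\begin{enumerate}
\item[(K)] (Kurtz \cite{Kur}.) Suppose that $\mu$ is of class $C^n$ off the
coordinate hyperplanes and that
\begin{equation}\label{marc}
|\eta^\alpha\partial^\alpha\mu(\eta)|\le1\qquad\text{for all }\alpha\in\{0,1\}^n .
\end{equation}
Then the Fourier multiplier operator $\mu(D)$ is bounded on $L^r(w)$ for every
$w\in A_{r,\mathcal R}$. Its norm is at most $\varphi([w]_r)$, where $\varphi$
is a nondecreasing function that depends only on $n$ and $r$.
\item[(E)] (Extrapolation \cite[Chapter 3]{CMP}.) Let $F,h\in L^2$, and let
$\varphi$ be nondecreasing. If
$\|F\|_{L^r(w)}\le\varphi([w]_r)\|h\|_{L^r(w)}$ for every
$w\in A_{r,\mathcal R}$, then $\|F\|_2\le C_{n,r,\varphi}\|h\|_2$.
\end{enumerate}

\begin{proposition}\label{prop mult}
Let $\Delta$ be an $(n-1)$-simplex and let $U$ be a finite set of unit vectors
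in the cone over $\Delta$. Let $T_v$, $v\in U$, be as in Definition
\ref{def sing}. If $g\in L^2$ and $\widehat g=0$ almost everywhere on
$\Gamma(\Delta)$, then
$$
\big\|\max_{v\in U}|T_vg|\big\|_2\le C(\#U)^{1/8}\|g\|_2 .
$$
\end{proposition}

\begin{proof}
The vertices $b_1,\dots,b_n$ of $\Delta$ form a basis of $\Rn$. In the
coordinates $y$ given by $x=\sum_iy_ib_i$, the frequency variables are
$\eta_i=b_i\cdot\xi$. This change of variables multiplies both sides of the
desired inequality by the same constant.

Write $g=g_++g_-$, where $\widehat{g_\pm}$ is the restriction of $\widehat g$
to the set on which $\pm\eta_i>0$ for all $i$. If $v=\sum_i\lambda_ib_i\in U$,
then $\lambda_i\ge0$ and $T_vg_\pm=\mu_v^\pm(D)g_\pm$, where
$$
\mu_v^\pm(\eta)=m_v\Big(\pm\sum_i\lambda_i|\eta_i|\Big).
$$
With $s=\sum_i\lambda_i|\eta_i|$ and $\alpha\in\{0,1\}^n$, we have
$$
|\eta^\alpha\partial^\alpha\mu_v^\pm(\eta)|
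=\prod_{i:\,\alpha_i=1}\lambda_i|\eta_i|\cdot\big|m_v^{(|\alpha|)}(\pm s)\big|
\le s^{|\alpha|}\big|m_v^{(|\alpha|)}(\pm s)\big|\le1 .
$$
So \eqref{marc} holds. For a Schwartz function $h$ put
$F=(\#U)^{-1/8}\max_{v\in U}|\mu_v^\pm(D)h|$. By (K) with $r=8$,
$$
\|F\|_{L^8(w)}^8\le\frac1{\#U}\sum_{v\in U}\|\mu_v^\pm(D)h\|_{L^8(w)}^8
\le\varphi([w]_8)^8\|h\|_{L^8(w)}^8 .
$$
Then (E) gives $\|F\|_2\le C\|h\|_2$. By density this extends to $h\in L^2$,
and we take $h=g_\pm$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm sing}}]
Enumerate $V$ as before and put $S_jg=P_*^{v_j}(T_{v_j}g)$. Condition (a) of
Lemma \ref{lem embed} is clear. If $\Delta$, $J$ and $g$ are as in (b), then
Lemma \ref{lem factor} gives
$$
\max_{j\in J}S_jg\le\mathcal M_\Delta\big(\max_{j\in J}|T_{v_j}g|\big).
$$
By \eqref{strong} and Proposition \ref{prop mult}, condition (b) holds with
$\beta=1/8$. Since $1/8<\gamma_{n-1}$, we obtain
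\begin{equation}\label{PT}
\big\|\max_{v\in V}P_*^v(T_vf)\big\|_2\le CN^{\gamma_{n-1}}\|f\|_2 .
\end{equation}
By \eqref{poisson}, this contains the $L^2$ estimate for $T_V$.

Now take $m_v(s)=-i\operatorname{sgn}s$, so that $T_v=H_v$. The operator
$P_t^vH_v$ is convolution along $v$ with the conjugate Poisson kernel
$s/(\pi(s^2+t^2))$, and
$$
\Big|\frac{\one_{|s|>t}}s-\frac s{s^2+t^2}\Big|\le\frac t{s^2+t^2}.
$$
The truncated integrals are continuous in $t$ for almost every $x$. Hence
$$
H_V^*f\le\max_{v\in V}P_*^v(H_vf)+M_Vf\qquad\text{almost everywhere,}
$$
and the $L^2$ estimate for $H_V^*$ follows from \eqref{PT} and Theorem
\ref{thm main}.

On the line, Mikhlin multipliers and the maximal Hilbert transform are of weak
type $(1,1)$; see \cite{Ste}. So $T_V$ and $H_V^*$ are of weak type $(1,1)$
with constant $CN$, and interpolation gives the range $1<p<2$.

Finally, take $f$, $x$ and $v$ as in part (III) of the proof of Theorem
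\ref{thm main}. The function $s\mapsto f(x-sv)$ is supported in $s>1$, so
$$
H_Vf(x)\ge\frac1\pi\int_{|x|-1}^{|x|+1}\frac{ds}s\ge\frac\delta\pi .
$$
This gives the same lower bound as for $M_V$.
\end{proof}

\begin{remark}
The estimates for $H_V$ and $H_V^*$ do not depend on (K) or (E). In that case
$T_vg_\pm=\mp ig_\pm$ for all $v\in U$, so Proposition \ref{prop mult} is
immediate.
\end{remark}

In the last proof the exponents are off-diagonal, as in \cite{CXY}, and the sum
over the whole grid converges.

\begin{proof}[\textbf{Proof of Theorem \ref{thm all}}]
Let $q>n$. Since $P_t^vf(x)$ is continuous in $(t,v)$, monotone convergence
reduces the claim to a bound for $\max_{v\in V}P_*^vf$ that is uniform over
finite sets $V$. As in Lemma \ref{lem embed}, we may assume that $V$ lies in
the cone over one $(n-1)$-simplex $\Delta_0$.

Normalize $\|\widehat f\|_{q'}=1$ and apply Lemma \ref{lem grid} with
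$d\nu=|\widehat f|^{q'}d\xi$. Since $q>2$, the Hausdorff--Young inequality
gives
$$
\|f_\Delta\|_q\le\rho^{(1-l)/q'},\qquad\|f^\Delta\|_q\le\rho^{-l/q'},
\qquad\Delta\in\D_l .
$$
By \eqref{telescope} and Lemma \ref{lem factor}, for every $L$,
$$
\max_{v\in V}P_*^vf\le\sum_{l=1}^L\Big(\sum_{\Delta\in\D_l}(\mathcal M_\Delta f_\Delta)^q\Big)^{1/q}
+\sum_{v\in V}M_vf^{\Delta_L(v)} .
$$
Taking norms and using \eqref{strong} and \eqref{count}, we obtain
$$
\big\|\max_{v\in V}P_*^vf\big\|_q\le C\sum_{l=1}^L\rho^{l\left(\frac{n-1}q-\frac1{q'}\right)}
+C(\#V)\rho^{-L/q'} .
$$
The series converges because $\frac{n-1}q-\frac1{q'}=\frac nq-1<0$. Letting
$L\to\infty$ gives a bound independent of $V$.

Conversely, let $f\ge\one_{B(0,2)}$ be a Schwartz function. For $|x|\ge1$, the
choice $v=x/|x|$, $t=|x|$ gives $P_t^vf(x)\ge c/|x|$. This function is not in
$L^q(\{|x|\ge1\})$ when $q\le n$.
\end{proof}

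\end{document}
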